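\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{definition}[thm]{Definition}

\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\iprod}[2]{\langle #1,#2 \rangle}
\def\S{{\cal S}}
\def\vol{{\rm Vol}}
\def\vrad{{\rm vrad}}
\def\tr{{\rm tr}\,}
\def\eps{{\varepsilon}}

\begin{document}
\title{A Mahler-type inequality for ball-bodies\\ in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We bound from below the volumes of an intersection $K$ of Euclidean unit balls in $\RR^n$ and of its $c$-dual $K^c$, and show that $k$-lenses are asymptotically extremal along the entire trade-off between the two volumes. In particular, the minimum of the sum of the volume radii of $K$ and $K^c$ is $\big((71-17\sqrt{17})/2\big)^{1/4}+O(1/n)$. A Mahler-type inequality of this kind was previously known in the plane. We also show that a body of constant width has at least $0.84^n/\sqrt2$ times the volume of the ball of the same width. This improves the base $\sqrt3-1\approx0.732$ obtained by Schramm in 1988.
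\end{abstract}

\section{Definitions and Main Results}\label{sec:first}

Throughout, $n\ge2$, $|\cdot|$ is the Euclidean norm, and $B_2^n$ is the unit ball, of volume $\kappa_n$. The volume radius of $K\subset \RR^n$ is $\vrad(K)=(\vol(K)/\kappa_n)^{1/n}$. We write $G$ for a standard Gaussian vector in $\RR^n$.

\begin{definition}
The $c$-dual of $A\subset\RR^n$ is $A^c=\bigcap_{a\in A}(a+B_2^n)$. A set of this form, other than $\emptyset$ and $\RR^n$, is called a ball-body. The class of ball-bodies is denoted by $\S_n$.
\end{definition}

We use the following facts from the study of this class by Artstein-Avidan and Florentin \cite[Sections 1 and 7.1]{AF}. The $c$-duality commutes with rigid motions, and every $K\in\S_n$ satisfies $K^{cc}=K$ and $K-K^c=B_2^n$. The bodies with $K=K^c$ are those of constant width $1$. A ball-body which is not a point has non-empty interior. Finally, for $1\le k\le n-1$ and $d\in[0,1]$, the $k$-lens
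\[
L_k(d)=\left\{(y,z)\in\RR^k\times\RR^{n-k}:\ |y|^2+\big(|z|+\sqrt{1-d^2}\big)^2\le1\right\}
\]
is a ball-body, and its $c$-dual is congruent to $L_{n-k}(\sqrt{1-d^2})$.

By the Brunn--Minkowski inequality, $\vrad(K)+\vrad(K^c)\le1$. In the plane, the reverse inequality is given in \cite[Section 3.6]{AF}.

\begin{thm}[Artstein-Avidan--Florentin]\label{thm:plane}
Among all $K\in\S_2$ of a given area, the lens minimizes the area of $K^c$. Moreover, $\vrad(K)+\vrad(K^c)\ge\sqrt{2-4/\pi}$.
\end{thm}

The proof expresses the area of $K^c$ through the area and perimeter of $K$, and then applies the reverse isoperimetric inequality of Borisenko and Drach \cite{BD}. Drach and Tatarko \cite{DT} have recently proved that inequality in every dimension. For $n\ge3$, however, $\vol(K^c)$ is an alternating sum involving all the intrinsic volumes of $K$, and we take a different route. Our bounds are stated in terms of the following function.

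\begin{definition}
For $\alpha,d\in[0,1]$ define $v(\alpha,d)\ge0$ by
\begin{equation}\label{eq:v}
v(\alpha,d)^2=\sup_{0<\eps<1}\ \eps^{1-\alpha}\left(1-\frac{1-d^2}{1-\eps}\right).
\end{equation}
\end{definition}

\begin{thm}\label{thm:main}
For every $K\in\S_n$ there exist $\alpha,d\in[0,1]$ such that
\[
\vol(K)\ge\frac{\kappa_n}{\sqrt2}\,v(\alpha,d)^n\qquad{\rm and}\qquad
\vol(K^c)\ge\frac{\kappa_n}{\sqrt2}\,v\big(1-\alpha,\sqrt{1-d^2}\big)^n .
\]
\end{thm}

For $\alpha=k/n$ the right hand sides are, up to a universal factor, the volumes of a $k$-lens and of its $c$-dual. This is the content of the next proposition, which is proved in Section \ref{sec:lenses}.

\begin{prop}\label{prop:lens}
For $1\le k\le n-1$ and $d\in[0,1]$,
\[
\kappa_n\,v(k/n,d)^n\le\vol(L_k(d))\le2\kappa_n\,v(k/n,d)^n .
\]
\end{prop}

Thus the first part of Theorem \ref{thm:plane} holds asymptotically in high dimensions, provided that lenses of all types are allowed.

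\begin{cor}\label{cor:diagram}
Let $K_n\in\S_n$ satisfy $\vrad(K_n)\to x$ and $\vrad(K_n^c)\to y$. Then there are $d$ and $(k_n)$ such that the lenses $L_{k_n}(d)\subset\RR^n$ satisfy
\[
\lim_{n\to\infty}\vrad(L_{k_n}(d))\le x\qquad{\rm and}\qquad\lim_{n\to\infty}\vrad(L_{k_n}(d)^c)\le y.
\]
\end{cor}

The second part of Theorem \ref{thm:plane} has the following counterpart.

\begin{thm}\label{thm:sum}
Let $\mu=\big(\frac{71-17\sqrt{17}}{2}\big)^{1/4}=0.8206\ldots$. For every $K\in\S_n$,
\[
\vrad(K)+\vrad(K^c)\ge2^{-\frac1{2n}}\mu .
\]
The constant $\mu$ is best possible: for $K=L_{\lfloor n/2\rfloor}(1/\sqrt2)$ the left hand side equals $\mu+O(1/n)$.
\end{thm}

We turn to the self-dual case, which is the Blaschke--Lebesgue problem. Schramm \cite{Schramm} proved that a body of constant width $1$ satisfies
\begin{equation}\label{eq:schramm}
\vol(K)\ge\Big(\sqrt{3+\tfrac2{n+1}}-1\Big)^n\,\vol(\tfrac12B_2^n).
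\end{equation}
To our knowledge the base $\sqrt3-1$ has not been improved since; see \cite[Section 6.3]{AF} and \cite{HPS}. In the other direction, Arman, Bondarenko, Nazarov, Prymak and Radchenko \cite{ABNPR} constructed, for large $n$, bodies of constant width $1$ with volume less than $0.891^n\,\vol(\frac12B_2^n)$. Theorem \ref{thm:sum} already replaces $\sqrt3-1$ by $\mu$, and a separate argument gives more.

\begin{thm}\label{thm:cw}
If $K\subset\RR^n$ is a body of constant width $1$, then
\[
\vol(K)\ge\frac{0.84^n}{\sqrt2}\,\vol(\tfrac12B_2^n).
\]
\end{thm}

This is stronger than \eqref{eq:schramm} for every $n\ge8$.

\section{The Free Energy of a Ball-Body}

For $K\in\S_n$ let
\[
F_K(x)=\max_{a\in K^c}|x-a|^2=|x|^2+2\psi_K(x),\qquad
\psi_K(x)=\max_{a\in K^c}\left(\tfrac12|a|^2-\iprod{x}{a}\right).
\]
Since $K=K^{cc}$, we have $K=\{F_K\le1\}$. The function $\psi_K$ is convex and Lipschitz. If $a$ attains the maximum at $x$, then $-a$ is a subgradient at $x$. Hence at every point of differentiability,
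\begin{equation}\label{eq:grad}
\nabla\psi_K(x)\in-K^c\qquad{\rm and}\qquad F_K(x)=|x+\nabla\psi_K(x)|^2 .
\end{equation}

\begin{definition}
The free energy of $K\in\S_n$ at temperature $h>0$ is
\[
\Phi_K(h)=-2h\log\left((2\pi h)^{-n/2}\int_{\RR^n}e^{-F_K/2h}\right)=-2h\log\EE\,e^{-\psi_K(\sqrt h\,G)/h}.
\]
\end{definition}

Note that $\Phi_{-K}=\Phi_K$. In this section we compare $\Phi_K$ with the volume of $K$, and then represent it by means of a martingale.

\subsection{Comparison with volume}

For $m\ge1$ put $c_m=\kappa_m\,m!\,m^{-m/2}(e/2\pi)^{m/2}$. In Stirling's formula $\Gamma(z+1)=\sqrt{2\pi z}\,(z/e)^ze^{\theta(z)}$, the function $\theta$ is decreasing and $0<\theta(z)<\frac1{12z}$. Substituting gives $c_m=\sqrt2\,e^{\theta(m)-\theta(m/2)}$, so that
\begin{equation}\label{eq:cm}
1\le c_m\le\sqrt2 .
\end{equation}

\begin{lem}\label{lem:volume}
Let $K\in\S_n$ have non-empty interior, and let $R=2^{\frac1{2n}}\vrad(K)$. There exists $h>0$ such that
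\begin{equation}\label{eq:Z}
\int_{\RR^n}e^{-F_K/2h}\le e^{-1/2h}\left(\frac{2\pi eR^2}{n}\right)^{n/2}.
\end{equation}
Equivalently, $\Phi_K(h)\ge1-nh\log\frac{eR^2}{nh}$.
\end{lem}

\begin{proof}
The function $f=(F_K-1)/2$ is convex, tends to infinity, and is negative in the interior of $K$. By Brunn--Minkowski, $g(t)=\vol(\{f\le t\})^{1/n}$ is concave on $[\min f,\infty)$. It is unbounded, so a supporting line at $t=0$ has positive slope. Write this slope as $g(0)/(nh)$. Then $g(t)\le g(0)(1+\frac t{nh})_+$ for all $t\in\RR$, and
\[
\int_{\RR^n}e^{-f/h}=\int_\RR g(t)^ne^{-t/h}\,\frac{dt}h\le\vol(K)\int_{-n}^\infty\Big(1+\frac un\Big)^ne^{-u}du=\vol(K)\,\frac{n!\,e^n}{n^n}.
\]
The last expression equals $c_n\vrad(K)^n(2\pi e/n)^{n/2}$, and we conclude by \eqref{eq:cm}.
\end{proof}

\subsection{A martingale representation}

The process used below is the F\"ollmer process \cite{Follmer} of the measure with density proportional to $e^{-F_K/2h}$, suitably scaled. Its use in geometric inequalities goes back to Borell \cite{Borell} and Lehec \cite{Lehec}. The construction is standard. The particular form of \eqref{eq:rep} comes from \eqref{eq:grad}.

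\begin{lem}\label{lem:rep}
Let $K\in\S_n$, $h>0$, and let $(B_t)_{t\in[0,1]}$ be a standard Brownian motion in $\RR^n$. There exist $P_0\in\RR^n$ and a process $(A_t)_{t\in[0,1)}$ of positive semi-definite matrices, adapted to the filtration of $B$, such that $\EE\int_0^1\tr A_t^2\,dt<\infty$,
\begin{equation}\label{eq:inKc}
\sqrt h\left(P_0+\int_0^1A_t\,dB_t\right)\in-K^c\quad{\it almost\ surely},
\end{equation}
and
\begin{equation}\label{eq:rep}
\Phi_K(h)=h\int_0^1\EE\left(2\,\tr A_t+t\,\tr A_t^2\right)dt .
\end{equation}
In particular, $\Phi_K(h)\ge0$.
\end{lem}

\begin{proof}
Let $\varphi(x)=\psi_K(\sqrt h\,x)/h$. By \eqref{eq:grad}, at points of differentiability we have $\sqrt h\,\nabla\varphi\in-K^c$ and
\begin{equation}\label{eq:euler}
\varphi(x)=\iprod{x}{\nabla\varphi(x)}+\tfrac12|\nabla\varphi(x)|^2 .
\end{equation}
For $t\in[0,1)$ set $\varphi_t(x)=-\log\EE\,e^{-\varphi(x+\sqrt{1-t}\,G)}$, so that $\Phi_K(h)=2h\,\varphi_0(0)$. This function is smooth in $(t,x)$, and the heat equation gives
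\[
\partial_t\varphi_t+\tfrac12\Delta\varphi_t=\tfrac12|\nabla\varphi_t|^2 .
\]
Marginals of log-concave functions are log-concave \cite{Prekopa}, so $\varphi_t$ is convex. The function $\frac{|x|^2}{2(1-t)}-\varphi_t(x)$ is the logarithm of a Laplace transform, so it is convex as well. Hence $0\le\nabla^2\varphi_t\le I/(1-t)$. Moreover, $\nabla\varphi_t(x)$ is a weighted average of values of $\nabla\varphi$, so $\sqrt h\,\nabla\varphi_t\in-K^c$. Since $\varphi$ is Lipschitz, $\varphi_t\to\varphi$ uniformly as $t\to1$.

It follows that the equation
\[
dX_t=dB_t-\nabla\varphi_t(X_t)\,dt,\qquad X_0=0,
\]
has a unique strong solution on $[0,1)$. The drift is bounded, so $X_t$ has a limit $X_1$ as $t\to1$, and by Girsanov's theorem the law of $X_1$ is absolutely continuous. Put $P_t=\nabla\varphi_t(X_t)$ and $A_t=\nabla^2\varphi_t(X_t)$. By It\^o's formula,
\[
dP_t=A_t\,dB_t,\qquad d\big(\varphi_t(X_t)\big)=\iprod{P_t}{dB_t}-\tfrac12|P_t|^2dt .
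\]
Thus $P_t$ is a bounded martingale. It converges almost surely and in $L^2$ to a limit $P_1$, which gives the square integrability of $A$, as well as \eqref{eq:inKc}. Letting $t\to1$ in $\varphi_t(y)\ge\varphi_t(X_t)+\iprod{P_t}{y-X_t}$ shows that $P_1$ is a subgradient of $\varphi$ at $X_1$. Therefore $P_1=\nabla\varphi(X_1)$ almost surely. Using \eqref{eq:euler} we get
\begin{align*}
2\varphi_0(0)&=2\,\EE\varphi(X_1)+\int_0^1\EE|P_t|^2dt\\
&=2\,\EE\iprod{X_1}{P_1}+\EE|P_1|^2+\int_0^1\EE|P_t|^2dt .
\end{align*}
Since $X_1=B_1-\int_0^1P_t\,dt$, we have $\EE\iprod{X_1}{P_1}=\int_0^1\EE(\tr A_t-|P_t|^2)\,dt$. Hence
\[
2\varphi_0(0)=2\int_0^1\EE\,\tr A_t\,dt+\int_0^1\left(\EE|P_1|^2-\EE|P_t|^2\right)dt .
\]
Finally, $\EE|P_1|^2-\EE|P_t|^2=\int_t^1\EE\,\tr A_s^2\,ds$, and \eqref{eq:rep} follows by Fubini's theorem.
\end{proof}

\section{$c$-Mahler in All Dimensions}

\subsection{Coupling a body with its $c$-dual}

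We run the processes of $K$ and of $-K^c$ with one Brownian motion, but on two different clocks. Couplings of two F\"ollmer processes were used by Eldan and Mikulincer \cite{EM} for the Shannon--Stam inequality. Courtade, Fathi and Mikulincer \cite{CFM} used a time-reversed coupling for the symmetrized Talagrand inequality, which is a dual form of Santal\'o's inequality. Here the coupling gives an inequality in the direction of Mahler's.

\begin{prop}\label{prop:coupling}
Let $K\in\S_n$, and let $h_1,h_2,\gamma>0$ and $\xi_1,\xi_2\in(0,1)$ satisfy
\[
h_1\xi_1\log\frac1{1-\xi_1}=h_2\xi_2\log\frac1{1-\xi_2}=\gamma^2 .
\]
Then
\[
\xi_1\Phi_K(h_1)+\xi_2\Phi_{K^c}(h_2)\le1+n\gamma^2 .
\]
\end{prop}

\begin{proof}
Let $K_1=K$ and $K_2=-K^c$. For $i=1,2$ and $r\in[0,1]$ define
\[
w_i(r)=(1-\xi_i)^r,\qquad\tau_i(r)=\frac{1-w_i(r)}{\xi_i}.
\]
Then $\tau_i$ is a smooth increasing bijection of $[0,1]$, and
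\begin{equation}\label{eq:clock}
\xi_i\sqrt{h_i\tau_i'}=\gamma\sqrt{w_i},\qquad\xi_i\tau_i=1-w_i .
\end{equation}
Let $W$ be a standard Brownian motion in $\RR^n$. The formula $B^i_{\tau_i(r)}=\int_0^r\sqrt{\tau_i'}\,dW$ defines a standard Brownian motion $B^i$. Let $A^i$ be the process given by Lemma \ref{lem:rep} for $K_i$, $h_i$ and $B^i$, and put
\[
M_i(r)=\sqrt{h_i\tau_i'(r)}\;A^i_{\tau_i(r)} .
\]
These are positive semi-definite matrices, adapted to the filtration of $W$.

Add the two vectors in \eqref{eq:inKc}. The sum is a constant vector plus $\int_0^1(M_1+M_2)\,dW$, and it lies in $-K_1^c-K_2^c=K-K^c=B_2^n$. By It\^o's isometry,
\begin{equation}\label{eq:budget}
\int_0^1\EE\,\tr(M_1+M_2)^2\,dr\le1 .
\end{equation}
On the other hand, substituting $t=\tau_i(r)$ in \eqref{eq:rep} and using \eqref{eq:clock},
\begin{equation}\label{eq:PhiM}
\xi_i\Phi_{K_i}(h_i)=\int_0^1\EE\left(2\gamma\sqrt{w_i}\,\tr M_i+(1-w_i)\,\tr M_i^2\right)dr .
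\end{equation}
Let $Z=\sqrt{w_1}M_1+\sqrt{w_2}M_2$. Expanding the squares gives the identity
\begin{multline*}
\tr(M_1+M_2)^2+n\gamma^2-\sum_{i=1}^2\left(2\gamma\sqrt{w_i}\,\tr M_i+(1-w_i)\,\tr M_i^2\right)\\
=\tr(Z-\gamma I)^2+2\left(1-\sqrt{w_1w_2}\right)\tr(M_1M_2).
\end{multline*}
The right hand side is non-negative, because $w_i\le1$ and the trace of a product of two positive semi-definite matrices is non-negative. Taking expectations, integrating in $r$, and using \eqref{eq:budget} and \eqref{eq:PhiM} completes the proof.
\end{proof}

\begin{rem}
Both error terms vanish when $\sqrt{w_1}M_1/\gamma$ and $\sqrt{w_2}M_2/\gamma$ are orthogonal projections onto complementary subspaces. This suggests why $k$-lenses appear: the functions $\psi$ of a $k$-lens and of its $c$-dual depend on complementary sets of coordinates.
\end{rem}

\subsection{From free energy to volume}

\begin{proof}[Proof of Theorem \ref{thm:main}]
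Since $v(\alpha,0)=0$ and $v(\alpha,1)=1$, the theorem is trivial when $K$ or $K^c$ is a point. We may thus assume that both have non-empty interior. Let $h_1,h_2$ be given by Lemma \ref{lem:volume} for $K$ and $K^c$ respectively, and let $R_1,R_2$ be the corresponding radii. Put $\eta_i=nh_i$, $\Phi_1=\Phi_K(h_1)$ and $\Phi_2=\Phi_{K^c}(h_2)$.

The function $\xi\mapsto\eta_i\xi\log\frac1{1-\xi}$ is a convex increasing bijection from $[0,1)$ onto $[0,\infty)$. Its inverse, which we denote by $\xi_i(u)$, is therefore concave. Proposition \ref{prop:coupling} with $n\gamma^2=u$ gives
\[
\Phi_1\xi_1(u)\le1+u-\Phi_2\xi_2(u)\qquad{\rm for\ all}\ u\ge0 .
\]
Since $\Phi_i\ge0$, the left hand side is concave and the right hand side is convex. Hence some affine function $b+\beta u$ lies between them, that is,
\[
\Phi_1\xi_1(u)\le b+\beta u,\qquad\Phi_2\xi_2(u)\le(1-b)+(1-\beta)u .
\]
Taking $u=0$ and $u\to\infty$ shows that $b,\beta\in[0,1]$.

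Given $\eps\in(0,1)$, choose $u$ with $\xi_1(u)=1-\eps$. The first inequality becomes $\Phi_1\le\frac b{1-\eps}+\beta\eta_1\log\frac1\eps$. Combining this with Lemma \ref{lem:volume} and the inequality $\log(ez)\le z$, we get
\[
1-\frac b{1-\eps}\le\eta_1\log\frac{eR_1^2\,\eps^{-\beta}}{\eta_1}\le R_1^2\,\eps^{-\beta}.
\]
By \eqref{eq:v} this means that $R_1\ge v(1-\beta,\sqrt{1-b})$. In the same way $R_2\ge v(\beta,\sqrt b)$. The theorem follows with $\alpha=1-\beta$ and $d=\sqrt{1-b}$.
\end{proof}

For the two consequences we record some regularity of $v$. By \eqref{eq:v}, it is lower semi-continuous on $[0,1]^2$. For $d>0$, the function $\log v(\cdot,d)$ is a finite supremum of affine functions, so it is continuous on $[0,1]$ and locally Lipschitz on $(0,1)$.

\begin{proof}[Proof of Corollary \ref{cor:diagram}]
Let $(\alpha,d)$ be a limit point of the parameters given by Theorem \ref{thm:main} for the bodies $K_n$. By lower semi-continuity, $x\ge v(\alpha,d)$ and $y\ge v(1-\alpha,\sqrt{1-d^2})$. Choose $1\le k_n\le n-1$ with $k_n/n\to\alpha$, and apply Proposition \ref{prop:lens} to $L_{k_n}(d)$ and to its $c$-dual.
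\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sum}]
Lemma \ref{lem:calculus} below shows that the minimum of $v(\alpha,d)+v(1-\alpha,\sqrt{1-d^2})$ is $\mu$, and that it is attained at $(\frac12,\frac1{\sqrt2})$. The inequality now follows from Theorem \ref{thm:main}. The assertion about $L_{\lfloor n/2\rfloor}(1/\sqrt2)$ follows from Proposition \ref{prop:lens}, since $v(\cdot,1/\sqrt2)$ is Lipschitz near $\frac12$.
\end{proof}

\section{Bodies of Constant Width}

When $K=K^c$, the map $\nabla\psi_K$ can be compared with its own reflection. We do this by means of the Hermite expansion. Related spectral arguments were used by Nishioka \cite{Nishioka} in $\RR^3$, and a Gaussian method was used by Hall, Prymak and Sujsuntinukul \cite{HPS} for the spherical problem. The positivity in the following lemma is the same as in Hu's correlation inequality for convex functions \cite{Hu}.

\begin{lem}\label{lem:hermite}
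Let $f:\RR^n\to\RR$ be convex and Lipschitz, and let $P=\nabla f=\sum_{k\ge0}P^{(k)}$ be the expansion of its gradient by Hermite degree. Put $p_k=\EE|P^{(k)}(G)|^2$. Then
\[
\sum_{k\ge2\ {\rm even}}p_k\le0.6\,p_1+1.525\sum_{k\ge3\ {\rm odd}}p_k .
\]
\end{lem}

\begin{proof}
The function $D(\rho)=\sum_{k\ge1}p_k\rho^k$ is continuous on $[-1,1]$. We claim that $D'(-a)\ge0$ for every $a\in(0,1)$. By Mehler's formula,
\[
\EE\,P\big(\sqrt a\,x+\sqrt{1-a}\,G\big)=\sum_{k\ge0}a^{k/2}P^{(k)}(x).
\]
The left hand side is the gradient of a smooth convex function of $x$, so its Jacobian matrix $J(x)$ is symmetric and positive semi-definite. The entries of the Jacobian matrix of $P^{(k)}$ have pure Hermite degree $k-1$, hence parity $(-1)^{k-1}$, and the sum of their second moments is $kp_k$. By orthogonality,
\[
0\le\EE\,\tr\big(J(G)J(-G)\big)=\sum_{k\ge1}(-1)^{k-1}kp_ka^k=aD'(-a),
\]
as claimed. In particular $D$ is non-decreasing on $[-1,0]$. Taking $a=4/5$,
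\[
0\le D(-a)-D(-1)+\frac a2D'(-a)=\sum_{k\ge1}(-1)^{k-1}m_kp_k,
\]
where $m_k=1+(\frac k2-1)a^k$. We have $m_1=0.6$, and $m_k\ge1$ for $k\ge2$. The sequence $m_k$ increases up to $k=6$ and is non-increasing from there on, with $m_6=1.524288$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cw}]
Let $r=0.42$ and $\sigma=r/\sqrt n$. Choose $x_0\in\RR^n$ minimizing the smooth, convex and coercive function $x\mapsto\EE F_K(x+\sigma G)$. Put
\[
X=x_0+\sigma G,\qquad P(x)=\nabla\psi_K(x_0+\sigma x).
\]
Then $P$ is the gradient of a convex Lipschitz function, and we use the notation of Lemma \ref{lem:hermite}. The gradient vanishes at the minimizer, so $\EE(X+P(G))=0$. By \eqref{eq:grad} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:EF}
\EE F_K(X)=\EE\big|\sigma G+P(G)-\EE P(G)\big|^2\le r^2+2r\sqrt{p_1}+\sum_{k\ge1}p_k .
\end{equation}
Again by \eqref{eq:grad}, $P$ takes its values in $-K^c=-K$, a set of diameter $1$. Therefore
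\[
4\sum_{k\ {\rm odd}}p_k=\EE|P(G)-P(-G)|^2\le1 .
\]
Together with Lemma \ref{lem:hermite} this gives
\[
\sum_{k\ge1}p_k\le1.6\,p_1+2.525\left(\tfrac14-p_1\right)=0.63125-0.925\,p_1 .
\]
We insert this into \eqref{eq:EF} and use $2r\sqrt{p_1}-0.925\,p_1\le r^2/0.925$, obtaining
\[
\EE F_K(X)\le0.1764+0.1908+0.63125<1 .
\]
Let $q$ be the density of $X$, so that $-\EE\log q(X)=\frac n2\log(2\pi er^2/n)$. By Jensen's inequality, for every $h>0$,
\[
\int_{\RR^n}e^{-F_K/2h}=\EE\,\frac{e^{-F_K(X)/2h}}{q(X)}\ge e^{-1/2h}\left(\frac{2\pi er^2}n\right)^{n/2}.
\]
Comparing with \eqref{eq:Z} yields $2^{\frac1{2n}}\vrad(K)\ge0.42$, which is the assertion.
\end{proof}

\section{Open problems}

Theorem \ref{thm:main} does not identify the exact minimizers in a fixed dimension. It loses a factor $\sqrt2$ in Lemma \ref{lem:volume}, and the parameter $\alpha$ need not be a multiple of $1/n$. In particular, for $n=2$ Theorem \ref{thm:plane} is more precise. We do not know whether $\vrad(K)+\vrad(K^c)\ge\mu$ in every dimension, or whether for even $n$ the minimizer is $L_{n/2}(1/\sqrt2)$.

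For bodies of constant width the optimal base remains unknown, and we make no claim that $0.84$ is sharp. By Theorem \ref{thm:cw} and \cite{ABNPR}, the lower and upper limits of $\min_K\big(\vol(K)/\vol(\frac12B_2^n)\big)^{1/n}$ lie in $[0.84,\,0.891]$. Since $0.84>\mu$, self-dual bodies are exponentially far from being extremal in Theorem \ref{thm:sum}.

\section{Appendix -- computations with $k$-lenses}

\subsection{The volume of a $k$-lens}\label{sec:lenses}

\begin{proof}[Proof of Proposition \ref{prop:lens}]
The cases $d=0,1$ are trivial, so let $0<d<1$. Put $\alpha=k/n$, $e_0=\sqrt{1-d^2}$ and $v=v(\alpha,d)$. For $\eps\in(0,1)$ we have $(|z|+e_0)^2\le|z|^2/\eps+e_0^2/(1-\eps)$. Hence $L_k(d)$ contains the ellipsoid
\[
\left\{(y,z):\ |y|^2+\frac{|z|^2}\eps\le1-\frac{e_0^2}{1-\eps}\right\}.
\]
The supremum of the volumes of these ellipsoids is $\kappa_nv^n$, which is the lower bound.

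For the upper bound, let $(p,q)$ maximize $p^\alpha q^{1-\alpha}$ on the convex set $\{p,q\ge0:\ p^2+(q+e_0)^2\le1\}$. The first order condition at $(p,q)$ shows that $L_k(d)\subseteq\{\alpha|y|/p+(1-\alpha)|z|/q\le1\}$, so
\begin{equation}\label{eq:bicone}
\vol(L_k(d))\le\kappa_k\kappa_{n-k}\frac{k!\,(n-k)!}{n!}\Big(\frac p\alpha\Big)^k\Big(\frac q{1-\alpha}\Big)^{n-k}.
\end{equation}
For $\eps=q/(q+e_0)$, the arithmetic-geometric mean inequality gives
\[
1-\frac{e_0^2}{1-\eps}=1-e_0(q+e_0)\ge p^2+\frac{q^2}\eps\ge\Big(\frac{p^2}\alpha\Big)^\alpha\Big(\frac{q^2}{(1-\alpha)\eps}\Big)^{1-\alpha}.
\]
Thus $(p/\sqrt\alpha)^k(q/\sqrt{1-\alpha})^{n-k}\le v^n$. Substituting in \eqref{eq:bicone}, we get $\vol(L_k(d))\le\kappa_nv^nc_kc_{n-k}/c_n$, and \eqref{eq:cm} completes the proof.
\end{proof}

\subsection{A minimization problem}

\begin{lem}\label{lem:calculus}
For all $\alpha,d\in[0,1]$,
\[
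v(\alpha,d)+v\big(1-\alpha,\sqrt{1-d^2}\big)\ge2v\big(\tfrac12,\tfrac1{\sqrt2}\big)=\mu .
\]
\end{lem}

\begin{proof}
At $(\frac12,\frac1{\sqrt2})$ the expression in \eqref{eq:v} is $\sqrt\eps\,\frac{1-2\eps}{2(1-\eps)}$. Its derivative has the sign of $2\eps^2-5\eps+1$, so it is maximal at $\eps_0=(5-\sqrt{17})/4$. The maximum is $\sqrt{\eps_0}\,(7-\sqrt{17})/8=\mu^2/4$, which proves the equality.

For the inequality, denote the two summands by $x$ and $y$, and put $\beta=1-\alpha$ and $b=1-d^2$. By symmetry we may assume $b\ge\frac12$. For all $s,t>0$,
\begin{equation}\label{eq:xy}
x^2\ge e^{-2\beta s}\Big(1-\frac b{1-e^{-2s}}\Big),\qquad y^2\ge e^{-2(1-\beta)t}\Big(1-\frac{1-b}{1-e^{-2t}}\Big).
\end{equation}

\medskip\noindent{\it Case 1: $\frac12\le b\le0.9$.} Let $s_0=-\frac12\log\eps_0=0.7588\ldots$ and $\lambda=\mu/(2s_0)=0.5407\ldots$, and define
\[
H(s,t)=(1-e^{-2s})(1-\lambda^2t^2e^s).
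\]
For $z\in[0,0.6]$ take $s=s_0+z$ and $t=s_0-z$. At $z=0$ we have $H(s,t)=\frac12$, by the first paragraph. At $z=0.6$ we have $H(s,t)=0.907\ldots$. Hence we can choose $z$ with $H(s,t)=b$. We show below that
\begin{equation}\label{eq:f}
f(z):=H(s,t)+H(t,s)-1\ge0 .
\end{equation}
Given this, $1-b\le H(t,s)$, and \eqref{eq:xy} yields
\begin{align*}
x+y&\ge\lambda t\,e^{(\frac12-\beta)s}+\lambda s\,e^{-(\frac12-\beta)t}\\
&\ge\lambda t\big(1+(\tfrac12-\beta)s\big)+\lambda s\big(1-(\tfrac12-\beta)t\big)=2\lambda s_0=\mu .
\end{align*}

To prove \eqref{eq:f}, write $f=1-2\eps_0\cosh2z-2\lambda^2(t^2\sinh s+s^2\sinh t)$. Expanding, and using $f(0)=0$, we get
\[
f(z)=a_1z\sinh z-a_2z^2\cosh z-2\eps_0(\cosh2z-1)-(1-2\eps_0)(\cosh z-1),
\]
where
\[
a_1=8\lambda^2s_0\cosh s_0=2.3111\ldots,\quad a_2=4\lambda^2\sinh s_0=0.9752\ldots,\quad\eps_0=0.21922\ldots.
\]
On $[0,0.6]$ we have $z\sinh z\ge z^2+z^4/6$, and
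\[
\cosh z\le1+\tfrac12z^2+0.043z^4\le1+0.516z^2,\qquad\cosh2z\le1+2z^2+0.71z^4 .
\]
(The Taylor coefficients are non-negative, so it suffices to check the upper bounds at $z=0.6$.) Substituting gives $f(z)\ge z^2(0.178-0.46z^2)\ge0$.

\medskip\noindent{\it Case 2: $0.9\le b\le0.97$.} Take $e^{-2s}=0.02$ and $e^{-2t}=0.7$. Then $e^{\beta t}\ge1+0.178\beta$, and by convexity $e^{-\beta s}\ge e^{-1.3}(2.3-\beta s)\ge0.62-0.53\beta$. By \eqref{eq:xy},
\[
x+y\ge(0.62-0.53\beta)\sqrt{\frac{0.98-b}{0.98}}+(1+0.178\beta)\sqrt{\frac{7(b-0.7)}3}.
\]
The right hand side is affine in $\beta$ and concave in $b$, so its minimum is attained at a corner of $[0,1]\times[0.9,0.97]$. Its values at $(0,0.9)$, $(1,0.9)$, $(0,0.97)$ and $(1,0.97)$ exceed $0.86$, $0.83$, $0.85$ and $0.94$ respectively. All of these are larger than $\mu$.

\medskip\noindent{\it Case 3: $b\ge0.97$.} If $b=1$ then $y=1$. Otherwise take $1-e^{-2t}=\sqrt{1-b}$ in \eqref{eq:xy}, which gives $y\ge1-\sqrt{1-b}\ge1-\sqrt{0.03}>0.826>\mu$.
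\end{proof}

\end{document}
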